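\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\G{\mathscr G}
\newcommand\B{\mathscr B}
\newcommand\C{\mathscr C}
\DeclareMathOperator{\core}{core}

\begin{document}

\title[The planar topological Tverberg theorem]{The planar topological Tverberg theorem\\ for any number of parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The topological Tverberg conjecture says that every continuous map from the simplex of dimension $(r-1)(d+1)$ to $\R^d$ identifies points of $r$ pairwise disjoint faces. It is true when $r$ is a prime power. For all other $r$ it is false in high dimensions, and the case of the plane has remained open, starting with $r=6$.

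We prove the conjecture for $d=2$ and every $r$. This settles the planar winding number conjecture of Sch\"oneborn and Ziegler, and it gives the topological version of Birch's theorem.

The new cases are proved without group actions. The triangles which wind an odd number of times around a point of the plane are encoded by a switching class of graphs. We show that a shortage of disjoint such triangles is certified by a Tutte--Berge barrier, and that the resulting certificates cannot be fitted together over the whole plane.
\end{abstract}

\maketitle

\section{Introduction and statement of central results}\label{sec:intro}

Tverberg's theorem \cite{Tverberg} states that for every affine map $f\colon\Delta_{(r-1)(d+1)}\to\R^d$ there are $r$ pairwise disjoint faces of the simplex whose images have a point in common. The planar case goes back to Birch \cite{Birch}. B\'ar\'any's \emph{topological Tverberg conjecture} asks for the same conclusion when $f$ is only continuous. We recall what is known about it in Section \ref{sec:intro:old}, and state our results in Section \ref{sec:intro:new}.

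\subsection{The topological Tverberg problem so far}\label{sec:intro:old}

The conjecture was proved for primes by B\'ar\'any, Shlosman, and Sz\H{u}cs \cite{BSS}, and for prime powers by \"Ozaydin \cite{Ozaydin} and Volovikov \cite{Volovikov}.

\begin{theorem}\label{thm:prime-power}
Let $d\geq 1$, let $r$ be a prime power, and let $f\colon\Delta_{(r-1)(d+1)}\to\R^d$ be continuous. Then there are pairwise disjoint faces $\sigma_1,\ldots,\sigma_r$ with $f(\sigma_1)\cap\cdots\cap f(\sigma_r)\neq\emptyset$.
\end{theorem}

These proofs rest on the non-existence of an equivariant map. For every other $r$ that map does exist \cite{Ozaydin}, already for $d=2$. Together with the Whitney trick of Mabillard and Wagner \cite{MW} and the constraint method, this led to counterexamples \cite{Frick,BFZ}. They are now known for all $d\geq 2r+1$ \cite{AMSW}; see also \cite{AKS}. The case $d=1$ is elementary. For the history, and for the open problem in the plane, we refer to the survey \cite{BaranySoberon}.

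Affine maps behave differently, and several recent papers use topology to obtain refinements of Tverberg's theorem for every $r$. Blagojevi\'c, Karasev, and Zsigri \cite{BKZ}, following \cite{Blagojevic}, get constrained Tverberg partitions from a constrained colorful Carath\'eodory theorem. Further results of this kind are in \cite{AvvakumovKarasev,BB}. All of them need the map to be affine.

For continuous maps to the plane, Sch\"oneborn and Ziegler \cite{SZ} showed that the conjecture is equivalent to a statement about winding numbers of triangles in drawings of the complete graph $K_{3r-2}$, their \emph{winding number conjecture}. Even the version with $3r$ vertices in place of $3r-2$ has been open. It is the planar case of a bound conjectured in \cite[Conj.\,5.5]{BFZ}, and it is known when $r$ or $r+1$ is a prime power or $2r+1$ is a prime \cite[Sec.\,3]{FS}. The general proof proposed by Frick and Sober\'on is incomplete, as they explain in the erratum to \cite{FS}.

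\subsection{New results in the plane}\label{sec:intro:new}

Our main result is that in the plane no assumption on $r$ is needed.

\begin{theorem}\label{thm:main}
Let $r\geq 2$ be any integer, and let $f\colon\Delta_{3r-3}\to\R^2$ be continuous. Then there are pairwise disjoint faces $\sigma_1,\ldots,\sigma_r$ with $f(\sigma_1)\cap\cdots\cap f(\sigma_r)\neq\emptyset$.
\end{theorem}

The number $3r-2$ of vertices is optimal, even for affine maps. By Theorem \ref{thm:prime-power} we may assume $r\geq 6$, and then we prove a stronger statement, the winding number conjecture modulo $2$. By a \emph{drawing} of a graph we mean a piecewise linear map to $\R^2$ in general position: its only multiple points are finitely many transversal double points in the interiors of edges. Adjacent edges may cross, and an edge may cross itself.

\begin{theorem}\label{thm:winding}
Let $r\geq 6$. In every drawing of $K_{3r-2}$ at least one of the following holds:
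\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item There is a vertex such that the other vertices can be partitioned into $r-1$ triangles, each with odd winding number around it.
\item There is a crossing of two disjoint edges such that the other vertices can be partitioned into $r-2$ triangles, each with odd winding number around it.
\end{enumerate}
\end{theorem}

The topological version of Birch's theorem, sought in \cite{FS}, follows. For $r\leq 5$ it is a known consequence of Theorem \ref{thm:prime-power}, with nonzero in place of odd winding numbers.

\begin{corollary}\label{crl:birch}
Let $r\geq 6$. In every drawing of $K_{3r}$ there are $r$ vertex-disjoint triangles which have odd winding number around a common point.
\end{corollary}

Section \ref{sec:method} describes the method and contains its only topological ingredient. Section \ref{sec:barriers} develops the matching theory of switching classes. In Section \ref{sec:structures} we study three exceptional configurations, and in Section \ref{sec:proofs} we prove the results above. The method depends on matchings in graphs, and we make no claim for $d\geq3$.

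\section{Outline of the method}\label{sec:method}

Throughout, $r\geq 6$ and $V$ is a set of $3r-2$ vertices. We identify a graph with its set of edges, and an edge with the pair of its endpoints. Thus $V-e$ has $3r-4$ elements for every pair $e$.

\subsection{Switching classes of a drawing}

To \emph{switch} a graph $G$ at a set $X\subseteq V$ is to exchange edges and non-edges between $X$ and $V-X$. The \emph{parity} of a walk in the complete graph on $V$ is the parity of the number of its steps along edges of $G$. For a closed walk it does not change under switching. In particular the \emph{odd triples}, those spanning one or three edges, depend only on the switching class of $G$. They also determine it, and are known as its two-graph \cite{Seidel}.

A \emph{pattern} $\G$ is given by a graph $G$ on $V$ and a set of pairs which are declared \emph{free}. Its \emph{representatives} are the graphs obtained from $G$ by switching and by adding or deleting free pairs. A pattern without free pairs is a switching class. We write $\G+e$ for the pattern in which the pair $e$ is also declared free.

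Let $f$ be a drawing of the complete graph on $V$. Its image is a connected plane graph. The \emph{nodes} of this graph are the points $f(v)$ and the crossings, its edges are called \emph{segments}, and its faces are called \emph{cells}.

Fix $v_0\in V$. For a cell $\kappa$, let $G_\kappa$ consist of the pairs $xy\subseteq V-v_0$ such that the triangle $v_0xy$ has odd winding number around $\kappa$. The four triangles on four vertices add up to zero modulo $2$. Hence the odd triples of $G_\kappa$ are exactly the triangles with odd winding number around $\kappa$. The \emph{pattern of the cell} is the switching class of $G_\kappa$. When we cross a segment of an edge $e$, the class changes by adding or deleting $e$.

The \emph{pattern of a segment or node} is obtained from that of an adjacent cell by declaring free all edges which pass through it. It does not depend on the choice of the cell. A segment has one free pair, a crossing has at most two, and at $f(v)$ all pairs containing $v$ are free.

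\subsection{A parity obstruction}

A \emph{carrier} of a node or segment $\sigma$ is a nonempty connected graph $\Gamma_\sigma$ on a subset of $V$ which contains no free pair of $\sigma$, and whose closed walks are all even in the pattern of $\sigma$. For $\sigma=f(v)$ we also require that $v$ is not a vertex of $\Gamma_\sigma$.

Suppose that every node and segment has a carrier. Suppose also that for each end of each segment we have chosen a \emph{transfer vertex}, common to the carriers of the segment and of the node at this end. Let $\sigma_1,\ldots,\sigma_m$ be the nodes and segments met in cyclic order along the boundary of a cell $\kappa$, and let $y_i$ be the transfer vertex between $\sigma_i$ and $\sigma_{i+1}$. Joining $y_{i-1}$ to $y_i$ in $\Gamma_{\sigma_i}$ for all $i$ gives a closed walk. Its parity $h(\kappa)\in\Z_2$ with respect to $G_\kappa$ does not depend on the joining walks.

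\begin{lemma}\label{lem:obstruction}
For every choice of carriers and transfer vertices, $\sum_\kappa h(\kappa)=1$ in $\Z_2$.
\end{lemma}

\begin{proof}
Pick a vertex $x_N$ of $\Gamma_N$ for each node $N$. For a segment $s$ of an edge $e$, with ends $N$ and $N'$, choose a walk $\gamma_s$ from $x_N$ to $x_{N'}$ which runs in $\Gamma_N$, $\Gamma_s$, and $\Gamma_{N'}$, changing carriers at the transfer vertices. It does not use $e$. We may compute every $h(\kappa)$ with these walks. So $\sum_\kappa h(\kappa)$ is the sum over all $s$ of the parity of $\gamma_s$ with respect to the symmetric difference $G_\kappa\triangle G_{\kappa'}$, where $\kappa,\kappa'$ are the two sides of $s$.

If $v_0\notin e$, this difference is $\{e\}$, and $s$ contributes $0$. If $e=v_0v$, it consists of all pairs at $v$ other than $e$. Then $s$ contributes $[x_N=v]+[x_{N'}=v]$, where brackets denote truth values. Along the edge $v_0v$ these terms add up to $[x_{f(v_0)}=v]+[x_{f(v)}=v]=[x_{f(v_0)}=v]$. As $x_{f(v_0)}\neq v_0$, the sum over all $v\neq v_0$ is $1$.
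\end{proof}

To compute $h(\kappa)$, choose for each $i$ a \emph{potential} $\phi_i$: a function from the vertices of $\Gamma_{\sigma_i}$ to $\Z_2$ such that walks from $x$ to $y$ in $\Gamma_{\sigma_i}$ have parity $\phi_i(x)+\phi_i(y)$ with respect to $G_\kappa$. Each $\phi_i$ is unique up to a constant, and for any choice of the constants
\begin{equation}\label{eq:holonomy}
h(\kappa)=\sum_{i=1}^m(\phi_i+\phi_{i+1})(y_i).
\end{equation}

From a drawing which violates Theorem \ref{thm:winding} we will construct carriers with $h(\kappa)=0$ for all cells. The idea of viewing a drawing as a family of cocycles which cannot be contracted coherently is due to Gromov \cite{Gromov}, who used it to find heavily covered points; see \cite{MatousekWagner} for the connection with switching. There the contractions come from cocycles with few simplices. Here they come from cocycles with few \emph{disjoint} simplices.

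\section{Barriers in switching classes}\label{sec:barriers}

\subsection{Definitions}

\begin{definition}
A \emph{barrier} $\B$ of a pattern is a family of pairwise disjoint nonempty subsets of $V$, called \emph{blocks}, such that for some representative $H$ no edge of $H$ and no free pair joins two different blocks. We call $H$ a \emph{witness}. The union of the blocks is $\core(\B)$, and $\B$ \emph{lies in} $U$ if $\core(\B)\subseteq U$. The number of blocks is $k(\B)$, and the \emph{weight} is
\[\omega(\B):=\sum_{C\in\B}\lceil |C|/2\rceil .\]
\end{definition}

Removing a vertex from an even block changes neither $k$ nor $\omega$. \emph{Whenever we choose a barrier, we take all its blocks to be odd.} We will use the following facts.
\begin{enumerate}[label=\normalfont{(B\arabic*)}]
\item\label{B:count} $\omega(\B)\geq k(\B)\geq 2\omega(\B)-|\core(\B)|$, and the second inequality is an equality if all blocks are odd.
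\item\label{B:delete} Deleting a vertex lowers the weight by at most $1$. Deleting two vertices lowers it by $2$ only if they lie in two different blocks.
\item\label{B:matching} If $\B$ lies in $U$, then a witness has at most $|U|-\omega(\B)$ disjoint edges in $U$, and so at most that many disjoint odd triples in $U$. Conversely, if a representative containing all free pairs has at most $m$ disjoint edges in $U$, then some barrier of weight at least $|U|-m$ lies in $U$.
\end{enumerate}
The converse in \ref{B:matching} is the Tutte--Berge formula. We need it in the following form \cite[Ch.\,3]{LovaszPlummer}: every graph $H$ has a set $S$ of vertices such that every component $C$ of $H-S$ is factor-critical, and the matching number of $H$ is $|S|+\sum_C(|C|-1)/2$. Here \emph{factor-critical} means that deleting any one vertex leaves a graph with a perfect matching.

A barrier is \emph{large} if its weight is at least $2r-1$. For a pair $e$, an \emph{$e$-barrier} is a barrier in $V-e$ of weight at least $2r-2$, and $e$ is \emph{light} if there is one. By \ref{B:count},
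\begin{equation}\label{eq:blocks}
k(\B)\geq r+s
\end{equation}
holds for a large barrier with $s:=|V-\core(\B)|\leq r-1$, and for an $e$-barrier with $s:=|V-e-\core(\B)|\leq r-2$. A large barrier, or an $e$-barrier, is \emph{finest} if it has the greatest number of blocks among all barriers of the same kind.

A set $P\subseteq U$ is a \emph{twin set in $U$} if, for some representative, no edge and no free pair contained in $U$ meets $P$. Equivalently, no such free pair meets $P$, and in some representative all vertices of $P$ have the same neighbors in $U$. For $U=V$ we simply say \emph{twin set}. If $|P|=r-1$, the singletons of $P$ together with the block $U-P$ form the \emph{twin barrier} of $P$. It is large for $U=V$, and it is an $e$-barrier for $U=V-e$.

\subsection{Packing odd triples}

The bound on odd triples in \ref{B:matching} is attained whenever there are enough vertices.

\begin{proposition}\label{prop:packing}
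Let $\mu$ be the least matching number in a switching class of graphs on a set $U$. If $|U|\geq 3\mu$ and $|U|\neq 6$, then there are $\mu$ pairwise disjoint odd triples.
\end{proposition}

\begin{proof}
Let $H$ attain $\mu$, take $S$ as in the Tutte--Berge formula, and let $\C$ be the set of components of $H-S$. Put $t_C:=(|C|-1)/2$ and $t:=\sum_Ct_C$. Then $\mu=|S|+t$ and
\begin{equation}\label{eq:components}
|\C|=|U|-|S|-2t\geq 2|S|+t .
\end{equation}
We define matroids on the ground set $\C$. For $s\in S$ take the loopless matroid of rank at most $2$ in which $C$ and $C'$ are parallel if $s$ is adjacent to all of $C\cup C'$ or to none of it. For $C\in\C$ take $t_C$ copies of the matroid of rank at most $1$ whose only loop is $C$.

Suppose that these matroids have pairwise disjoint independent sets of total size $2|S|+t$. Choose a vertex $x_C$ in every component so that, if $\{C,C'\}$ is the set assigned to $s$, exactly one of $x_C,x_{C'}$ is adjacent to $s$. Then $sx_Cx_{C'}$ is odd. Take a perfect matching of each $C-x_C$. Extend its $t_C$ edges by the vertices $x_{C'}$ of the $t_C$ components assigned to the matroids of $C$. Altogether we get $\mu$ disjoint odd triples.

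By the matroid union theorem \cite{Oxley}, the independent sets exist if
\begin{equation}\label{eq:union}
|\C-\mathscr Z|+\sum_j\rho_j(\mathscr Z)\geq 2|S|+t\qquad\text{for all }\mathscr Z\subseteq\C,
\end{equation}
where the $\rho_j$ are the rank functions. For $\mathscr Z=\emptyset$ this is \eqref{eq:components}. For $|\mathscr Z|\geq2$ it says that $|\C-\mathscr Z|\geq|S_0|$, where $S_0$ consists of those $s\in S$ adjacent to all or none of $\bigcup\mathscr Z$. Switch at some vertices of $S_0$ so that $S_0$ has no neighbors in $\bigcup\mathscr Z$, and merge $S_0$ and the components outside $\mathscr Z$ into one block. By \ref{B:matching} the new graph has matching number at most
\[\mu-|S_0|+\big\lfloor(|S_0|+|\C-\mathscr Z|)/2\big\rfloor,\]
so the minimality of $\mu$ gives the inequality. For $\mathscr Z=\{C\}$, condition \eqref{eq:union} reads $|\C|-1\geq|S|+t_C$. By \eqref{eq:components} this fails only if $|U|=3\mu$ and $H$ consists of a factor-critical graph $C$ on $2\mu+1$ vertices and $\mu-1$ isolated vertices.

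Consider this last case, in which $\mu\neq2$. We are done if some perfect matching of some $C-v$ has an edge which forms an odd triple with $v$, since the other edges can be extended by the isolated vertices. So assume:
\begin{center}
$(*)$\quad every $v\in C$ is adjacent to exactly one end of each edge of each perfect matching of $C-v$.
\end{center}
Then $C$ is $\mu$-regular. Fix $v$ and a perfect matching $L$ of $C-v$. Two of the $\mu$ non-neighbors of $v$ are adjacent, because otherwise each of them is adjacent to all neighbors of $v$, and these have degree greater than $\mu$. Two such non-neighbors, their partners in $L$, and $v$ form a $5$-cycle $D$. In particular $\mu\geq3$, and $L$ has an edge $xy$ disjoint from $D$.

For each $p\in D$ some perfect matching of $C-p$ contains $xy$. So by $(*)$ each vertex of $D$ is adjacent to exactly one of $x,y$. Say $x$ is adjacent to $p\in D$. Then $C-y$ has a perfect matching containing $xp$ and two edges of $D-p$, so $y$ has exactly two neighbors on $D$. By the same argument $x$ has exactly two. But $D$ has five vertices, a contradiction.
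\end{proof}

Together with \ref{B:matching} this gives the form in which we use the proposition.

\begin{corollary}\label{crl:packing}
Let $U\subseteq V$ contain no free pair, and let $3m\leq|U|\neq6$. If a barrier of weight at least $|U|-m$ lies in $U$, then $U$ contains $m$ disjoint odd triples, or a barrier of weight at least $|U|-m+1$ lies in $U$.
\end{corollary}

\subsection{Comparing two barriers}

Let $\B_1,\B_2$ be barriers of one pattern. Choose witnesses $H_1,H_2$ which differ only by switching, and put $W:=\core(\B_1)\cap\core(\B_2)$. The \emph{difference} of the two barriers is the indicator function $\phi\colon W\to\Z_2$ of the set at which we switch. Let $m_i$ be the number of blocks of $\B_i$ which meet $W$.

Call $x,y\in W$ \emph{apart} if they lie in different blocks of $\B_1$ and in different blocks of $\B_2$. Then $xy$ is an edge of neither witness, so $\phi(x)=\phi(y)$. The \emph{main part} $M$ is the set of vertices of $W$ which are apart from some other vertex. The barriers are \emph{compatible} if $\phi$ is constant.

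\begin{lemma}\label{lem:compare}
With this notation:
\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item\label{cmp:common} Compatible barriers have a common witness.
\item\label{cmp:cross} Let $m_1,m_2\geq2$ and $\max\{m_1,m_2\}\geq3$. Then $M\neq\emptyset$, and $\phi$ is constant on $M$. If $M\neq W$, there are blocks $C_i\in\B_i$ with $W\subseteq C_1\cup C_2$ and $M=W-(C_1\cap C_2)$, and we say that the barriers \emph{form a cross}. In this case $|M|\geq m_1+m_2-2$, and replacing $C_1$ in $\B_1$ by the nonempty sets $C\cap W$ with $C_2\neq C\in\B_2$ gives a barrier $\B_{12}$ with $k(\B_1)+m_2-2$ blocks.
\item\label{cmp:one} Let $W$ lie in one block $C_1$ of $\B_1$, and let $j\in\Z_2$. Then replacing $C_1$ in $\B_1$ by the nonempty sets $C\cap\phi^{-1}(j)$ with $C\in\B_2$ gives a barrier $\B^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $H_2$ is $H_1$ switched at a set $X$ disjoint from $W$. Switch $H_1$ at $X-\core(\B_1)$. The result agrees with $H_i$ on $\core(\B_i)$ for $i=1,2$.

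(2) Arrange $W$ in a table whose rows are the blocks of $\B_1$ and whose columns are the blocks of $\B_2$. Join two occupied positions if they share neither a row nor a column. Two edges in different components of this graph would be the diagonals of a rectangle. But there is an occupied position outside the rectangle, and it is joined to an end of each diagonal. So all edges lie in one component, and $\phi$ is constant on $M$. If a position $(C_1,C_2)$ is isolated, then $W\subseteq C_1\cup C_2$. As $m_1,m_2\geq2$, no other position is then isolated, and the bound on $|M|$ follows.

In both (2) and (3) the new blocks lie in a part of $C_1$ on which $\phi$ is constant. There $H_1$ agrees with $H_2$, so $H_1$ is a witness for the new family.
\end{proof}

\begin{lemma}\label{lem:finest}
A finest $e$-barrier $\B_1$ is compatible with every barrier $\B_2$ in $V-e$ which has weight at least $2r-3$ and at least $r$ blocks.
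\end{lemma}

\begin{proof}
With $s$ as in \eqref{eq:blocks} we have $k(\B_1)\geq r+s$ and $m_2\geq r-s\geq2$. If $s=r-2$, all blocks of $\B_1$ are singletons. Then any two vertices of $W$ in different blocks of $\B_2$ are apart, and $\phi$ is constant.

Otherwise $m_2\geq3$. If the barriers formed a cross, $\B_{12}$ would have at least $2r-2$ blocks, and more than $\B_1$. This is impossible as $\B_1$ is finest. If $m_1=1$, then $\core(\B_2)$ avoids $k(\B_1)-1\geq r-1+s$ vertices of $V-e$. This forces $s=0$ and $k(\B_1)=r$, and $\B_2$ consists of $2r-3$ singletons. Then one of the $\B^j$ has at least $2r-2$ blocks, which is again impossible. Hence $M=W$.
\end{proof}

\subsection{Spare vertices}\label{sec:spare}

In this subsection we consider a switching class on $V$. A vertex $x$ is \emph{spare} if $V-x$ can be partitioned into odd triples. By \ref{B:matching}, a spare vertex lies in the core of every large barrier.

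A \emph{split pair} consists of two disjoint twin sets $P,P'$ of size $r-1$ such that $pp't$ is odd for all $p\in P$, $p'\in P'$, and $t\notin P\cup P'$. Every vertex outside $P\cup P'$ is then spare. Moreover,
\begin{equation}\label{eq:split}
\text{for $p\in P$ and $u\notin P$, at least $r-1$ odd triples contain both $p$ and $u$.}
\end{equation}
Lying in no common odd triple is an equivalence relation on $V$, and by \eqref{eq:split} the sets $P,P'$ are equivalence classes. At most three classes have size $r-1$, and they do not cover $V$. Consequently, \emph{if there is a spare vertex, there is one outside the sets of all split pairs}.

The twin barriers of a split pair $P,P'$ have main part $P\cup P'$. Their difference takes one value there, and the other value on the rest of $V$. The next lemma says that in no other case do large barriers disagree on spare vertices.

\begin{lemma}\label{lem:spare}
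Let $\B_1,\B_2$ be large barriers with odd blocks.
\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item\label{sp:rows} We have $m_1+m_2\geq2r$. If both remain barriers when some pair is declared free, then $m_1,m_2\geq2$.
\item\label{sp:const} Suppose that they are not the twin barriers of a split pair. Then $\phi$ takes the same value at all spare vertices. If $m_1,m_2\geq2$, this is its value on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s_i:=|V-\core(\B_i)|$. By \eqref{eq:blocks} we have $m_1\geq r+s_1-s_2\geq1$ and $m_2\geq r+s_2-s_1\geq1$.

Suppose that $m_1=1$; the case $m_2=1$ is symmetric. Then $s_1=0$ and $s_2=r-1$. So $\B_1$ is the twin barrier of $P:=V-\core(\B_2)$, and $\B_2$ consists of the singletons of $V-P$. Every pair joins two blocks of one of these barriers, which proves (1). The odd triples are the transversals of $P$, $\phi^{-1}(0)$, $\phi^{-1}(1)$. A spare vertex must lie in the one of these sets which has $r$ elements, and (2) follows in this case.

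Now let $m_1,m_2\geq2$, and let $x$ be a spare vertex at which $\phi$ differs from its value on $M$. Then the barriers form a cross and $x\in C_1\cap C_2$. The barrier $\B_{12}$ avoids $x$, so it is not large, while it has at least $2r-2+s_2$ blocks. Hence $s_2=0$, and by symmetry $s_1=0$. It follows that $\B_{12}$ has exactly $2r-2$ blocks, each of weight $1$. So $\B_1$ and $\B_2$ are the twin barriers of disjoint sets $P$ and $P'$, and $P\cup P'$ contains no odd triple.

Let $R:=V-P-P'$, which has $r$ elements. In a partition of $V-x$ into odd triples, each triple has exactly one vertex in $R$, and hence one in $P$ and one in $P'$. As $P,P'$ are twin sets, $pp't$ is therefore odd for all $t\in R-x$. Finally, $xp'$ is not an edge of $H_2$ and $\phi(x)\neq\phi(p')$, so it is an edge of $H_1$, and $pp'x$ is odd too. Thus $P,P'$ is a split pair.
\end{proof}

\section{Tripartite structures, and light pairs therein}\label{sec:structures}

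We would like a large barrier to survive when a light pair is declared free. This fails near the configuration of three equal clusters, which is extremal for Birch's theorem. Here we determine all the failures.

\subsection{The three structures}

In each row of Table \ref{tbl:structures}, the \emph{model} is the complete tripartite graph with classes $X,Y,Z$, with the remaining vertex, if there is one, isolated.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|l|l|l|}
\hline
Type & $|X|,\ |Y|,\ |Z|$ & Special vertices & Loose pairs & Anchors\\\hline
I & $r-1,\ r-1,\ r-1$ & $a\notin X\cup Y\cup Z$ & at $a$, or inside $Z$ & $a$\\\hline
II & $r,\ r-1,\ r-1$ & $a,b\in X$, $c\in Y$ & inside $T$ or inside $Z$ & $a,b$\\\hline
III & $r-1,\ r-1,\ r-1$ & $a\in X$, $b\in Y$, $c\in Z$, & inside $T$ & $a,b,c$\\
 & & $q\notin X\cup Y\cup Z$ & & \\\hline
\end{tabular}
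\medskip
\caption{The three structures. In types II and III we put $T:=\{a,b,c\}$.}
\label{tbl:structures}
\end{table}

\begin{definition}
A pattern has a \emph{structure} of one of these types if, for some choice of the data in the table, all free pairs are loose and some representative agrees with the model on all pairs which are not loose. In types II and III a loose pair is \emph{active} if it is free or this representative differs from the model on it. The structure is \emph{tight}
\begin{itemize}
\item in type I, if none of $X,Y,Z$ is a twin set;
\item in type II, if all pairs inside $T$ and at least one pair inside $Z$ are active;
\item in type III, if all pairs inside $T$ are active.
\end{itemize}
A pattern is \emph{good} if it has a large barrier or a structure.
\end{definition}

The complement of an anchor can be partitioned into odd triples without loose pairs: take transversals of the classes, using $q$ in place of the anchor in type III. So anchors are spare, however the free pairs are resolved into edges and non-edges. Barriers and structures also survive when some free pairs are resolved.

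\begin{lemma}\label{lem:reduce}
A pattern with a structure which is not tight has a large barrier, or a tight structure of type I whose anchor is one of the given anchors.
\end{lemma}

\begin{proof}
In type I there is a twin barrier. In type III, say $bc$ is not active. After switching at $q$ we have type I with anchor $a$ and classes $Y$, $Z$, $X-a+q$.

Consider type II. If no pair in $Z$ is active, then $Z$ is a twin set. If $bc$ or $ac$ is not active, we have type I with anchor $a$ or $b$ respectively. If $ab$ is not active, the singletons of $X$ and the block $(Y\cup Z)-c$ form a large barrier.
\end{proof}

\subsection{Light pairs of tight structures}

\begin{lemma}\label{lem:light-I}
Let $\G$ have a tight structure of type I, and let $e$ be light. Then $\G+e$ has a structure. Moreover, $e$ contains $a$, or lies inside a class, or is a pair $xy$ with $x\in X$, $y\in Y$ such that $X-x$ and $Y-y$ are twin sets.
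\end{lemma}

Since $X$ and $Y$ are not twin sets, there is at most one pair of the last kind.

\begin{proof}
We may assume that $e$ is not loose. Let $\B_1$ be a finest $e$-barrier, with $s$ as in \eqref{eq:blocks}. Let $\B_2$ consist of the singletons of $X\cup Y$; switching at $X$ shows that this is a barrier. Then $m_2\geq 2r-4-s\geq3$. The two barriers do not form a cross, since $\B_{12}$ would lie in $V-e$ and have at least $3r-6$ blocks, and more than $\B_1$. Two cases remain.

\smallskip\noindent
\emph{The barriers are compatible.} Let $H$ be a common witness containing all free pairs. It has no matching of size $r-1$ in $V-e$. In $H$ the set $X\cup Y$ is independent, and every vertex of $Z$ is adjacent to all of one of the sets $X,Y$ and to none of the other. As $X$ and $Y$ are not twin sets, $a$ has a neighbor in each. Up to exchanging $X$ and $Y$ there are three possibilities for $e$.

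Suppose that $e$ joins $X$ to $Z$. Match $a$ into $Y$, and then the $r-2$ vertices of $Z-e$ into what is left of $X\cup Y$. This matching has size $r-1$, which is impossible.

Suppose that $e\subseteq X$. Match $a$ into $Y$. We could add $r-2$ further edges meeting $Z$ if some vertex of $Z$ were adjacent to $Y$, or if $Z$ contained an edge. So neither happens. Then $\G+e$ has a structure of type I, with the roles of $X$ and $Z$ exchanged.

Suppose that $e=xy$ with $x\in X$, $y\in Y$. As $Z$ cannot be matched into $(X\cup Y)-e$, all of $Z$ is adjacent to the same class, say $X$. Then $a$ has no neighbor in $Z$ or in $Y-y$, since such an edge could be extended by $r-2$ edges between $Z$ and $X-x$. As $Z$ is not a twin set, it contains an edge. An edge from $a$ to $X-x$ could be extended by this edge and by $r-3$ edges between $Z$ and $X-x$. So the only neighbors of $a$ are $x$ and $y$. After switching at $Y+a$ we see that $\G+e$ has a structure of type II, with classes $Y+a$, $X$, $Z$ and $T=\{a,y,x\}$.

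\smallskip\noindent
\emph{The set $W$ lies in one block $C_1$ of $\B_1$.} The other blocks, at least $r-1+s$ of them, lie in $Z+a$. So $k(\B_1)\leq r+1$. One of them contains a vertex $z\in Z$, which has no neighbor in $W$ in the witness. The triples $zxx'$ with $x,x'\in X$ are even, so $X\cap W$ is independent in the witness, and so is $Y\cap W$. We may therefore replace $C_1$ by the singletons of either set. As $\B_1$ is finest, the result has at most $2r-3$ blocks. Thus each of $X,Y$ has at least $1+s$ vertices outside $W$, while together they have at most $2+s$.

It follows that $s=0$, $k(\B_1)=r$, and $e=xy$ with $x\in X$, $y\in Y$. The blocks other than $C_1$ are singletons, and they form a twin set $A\subseteq Z+a$ in $V-e$. In particular, only $ax$ and $ay$ can be free. Take a representative agreeing with the model outside the loose pairs. In it the vertices of $A\cap Z$ have the same neighbors in all of $V$. Since $Z$ is not a twin set, $A=Z-q+a$ for some $q\in Z$.

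Switch at $a$ if necessary, so that all of $A$ has the same neighbors in $V-e$. Then $q$ is adjacent to all or none of $A$. In the second case $Z$ would be a twin set. So $q$ is adjacent to every other vertex, and switching at $q$ isolates it. Hence $\G+e$ has a structure of type III, with classes $A,X,Y$ and $T=\{a,x,y\}$.

\smallskip
In both situations with $e=xy$, the description obtained shows that $X-x$ and $Y-y$ are twin sets.
\end{proof}

\begin{lemma}\label{lem:light-II-III}
For a tight structure of type II or III, the light pairs are exactly the loose pairs.
\end{lemma}

\begin{proof}
If $e\subseteq T$, then $V-e$ has a twin set of size $r-1$. In type II it is $Y$ for $e=ab$ and $X-e$ otherwise, and in type III it is the class which avoids $e$. If $e\subseteq Z$ in type II, then $T$ and the singletons of $(X\cup Y)-T$ form an $e$-barrier.

Conversely, let $e$ be light but not loose. Resolve the free pairs so that the graph differs from the model on all active pairs. Call a pair $g\subseteq V-e$ \emph{removable} if $V-e-g$ can be partitioned into odd triples. By \ref{B:matching} and \ref{B:delete}, a removable pair joins two different blocks of the $e$-barrier, so it is not an edge of the witness. It is therefore enough to find a cycle of removable pairs whose parity is odd.

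\emph{Type III.} Name the classes so that $e$ meets $X$ and avoids $b$ and $c$. Every pair between $Y-e$ and $Z-e$ is removable. Indeed, what remains is either three classes of size $r-2$, or $q$ and three classes of sizes $r-2$, $r-2$, $r-3$. We let $q$ join the short class, and form transversals with at most one vertex of $T$ each. For $y\in Y-T-e$ and $z\in Z-T-e$, the cycle $bcyz$ has odd parity.

\emph{Type II.} Suppose first that $e$ meets $Y$ and avoids $a$ and $b$. Consider the pairs $g$ inside $X-e$; they include the odd triangle $abx$ for $x\in X-T-e$. Otherwise $e$ meets $X$ and avoids $c$ and, say, $a$. Then consider the pairs $g$ between $X-e$ and $Y-e$; they include the cycle $acxy$ of odd parity, for $x\in X-T-e$ and $y\in Y-T-e$.

In either case, deleting $g$ and a suitable end of $e$ leaves classes of sizes $r-2$, $r-2$, $r-1$. If the other end of $e$ lies in $Z$, the classes of $V-e-g$ have equal sizes. If not, we first remove an odd triple consisting of an active pair of $Z$ and a vertex of the larger of the other two classes, and then they have equal sizes. These sizes are at least $r-3\geq3$, so we can form transversals which keep $c$ away from $a$ and $b$. Hence $g$ is removable.
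\end{proof}

We connect the anchors of a tight structure by \emph{links}. In type II the link is a path $a\,p\,b$ with $p\notin T$. In type III the link of two anchors $t,t'$ is a path $t\,p\,t'$, where $p\notin T$ lies in the third class. Links contain no loose pair and are even in the model. In type I there is no link.

\begin{corollary}\label{crl:tight}
A pattern with a tight structure has no large barrier. All its tight structures have the same anchors, and any two links of the same two anchors form an even closed walk.
\end{corollary}

\begin{proof}
In type I every pair $e$ at $a$ is light, since $X$ or $Y$ is a twin set in $V-e$. By Lemmas \ref{lem:light-I} and \ref{lem:light-II-III}, no other vertex has this property, and in types II and III no vertex has it.

Suppose there is a large barrier. By \ref{B:delete}, every pair which does not join two blocks is light. A vertex outside the core would thus be an anchor, which is impossible as anchors are spare. So the core is $V$. By the two lemmas some transversal of $X,Y,Z$ contains no light pair. It is odd and meets three different blocks, a contradiction.

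The light pairs determine the type, the anchor in type I, and the set $T$ otherwise. For $t,t'\in T$ compare the parities of the paths $t\,p\,t'$ with $p\notin T$. In type II they all agree exactly when $\{t,t'\}=\{a,b\}$. In type III one parity occurs $r-1$ times and the other $2r-4$ times, and links have the former.
\end{proof}

\subsection{Freeing a light pair}

\begin{proposition}\label{prop:extend}
If $\G$ is good and $e$ is light for $\G$, then $\G+e$ is good.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:reduce}, \ref{lem:light-I}, and \ref{lem:light-II-III} we may assume that $\G$ has a large barrier. Let $\B_1$ be a finest large barrier and $\B_2$ a finest $e$-barrier, with $s_1,s_2$ as in \eqref{eq:blocks}.

If they are compatible, take a common witness containing all free pairs. It has at most $r-1$ disjoint edges, and at most $r-2$ in $V-e$. Adding $e$ thus creates no matching of size $r$, and $\G+e$ has a large barrier by \ref{B:matching}.

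Suppose that they are not compatible. By Lemma \ref{lem:finest}, deleting $e$ from $\B_1$ leaves at most $r-1$ blocks. So $k(\B_1)\leq r+1$ and $s_1\leq1$, and $e$ contains at least $s_1+1$ singleton blocks of $\B_1$. In particular,
\begin{equation}\label{eq:max}
\text{every barrier with more than $r+1$ blocks has weight at most $2r-2$.}
\end{equation}
As $m_2\geq r-1\geq3$, Lemma \ref{lem:compare} leaves two cases. In both, let $A_1$ be the union of the blocks of $\B_1$ other than $C_1$. There are at least $r-1+s_1$ of these blocks.

\smallskip\noindent
\emph{The set $W$ lies in one block $C_1$.} The core of $\B_2$ avoids $A_1$, so it has at most $2r-1$ vertices. Hence $\B_2$ consists of singletons and at most one triple. Put $W_j:=\phi^{-1}(j)$, and let $\omega_j$ be the total weight of the new blocks of $\B^j$. Then $\omega_0+\omega_1\geq\omega(\B_2)-s_1\geq 2r-2-s_1$. If $\omega_j\geq r-s_1$, then $\B^j$ is large and has at least $2r-3$ blocks, contrary to \eqref{eq:max}. Therefore $s_1=0$, $\omega_0=\omega_1=r-1$, and $\omega(\B_2)=2r-2$. By \eqref{eq:max} once more, $A_1$ consists of exactly $r-1$ singletons, so it is a twin set.

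On $W$ the graph $H_1$ is complete bipartite between $W_0$ and $W_1$, except inside the blocks of $\B_2$. After switching at $A_1$ we get, with the same exception, the complete tripartite graph on $W_0,W_1,A_1$. The pair $e$ avoids $W$, and the free pairs of $\G$ avoid $A_1$.

If $\B_2$ has only singletons, then one vertex lies outside $W\cup A_1$, and $\G+e$ has a structure of type I with $Z=A_1$. Otherwise $W=V-A_1$, and $\B_2$ has one triple $T$. If $T$ meets both sets $W_j$, then their sizes are $r$ and $r-1$, and $\G+e$ has a structure of type II with $Z=A_1$. If $T$ avoids $W_j$, then $W_j$ is a twin set of $\G+e$ of size $r-1$, and there is a large barrier.

\smallskip\noindent
\emph{The barriers form a cross.} Then $\B_{12}$ has at least $(r+s_1)+(r+s_2-s_1)-2$ blocks. By \eqref{eq:max} we have $s_2=0$, this count is exact, and all blocks of $\B_{12}$ have weight $1$. This means the following. The set $A_1$ has $r-1+s_1$ elements and is a twin set in $\core(\B_1)$. The union $A_2$ of the blocks of $\B_2$ other than $C_2$ has $r-1$ elements and is a twin set in $V-e$. It is disjoint from $A_1$, and it contains $V-\core(\B_1)$. Also, $A_1$ contains at least $s_1+1$ ends of $e$.

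Let $s_1=0$, and write $e=ab$ with $b\in A_1$. As $A_1$ is a twin set, $A_2$ is a twin set in $V-a$. If $a\in A_1$ as well, then $A_2$ is a twin set of $\G+e$, and we are done. Otherwise put $Z:=V-A_1-A_2-a$. In $H_1$ the vertices of $A_1$ are isolated, $A_2$ is independent, and each $z\in Z$ is adjacent to all or none of $A_2$. In the second case the singletons of $A_1\cup A_2\cup\{z\}$ would contradict \eqref{eq:max}. Switching at $A_1$ now shows that $\G+e$ has a structure of type I with classes $A_1,A_2,Z$.

Let $s_1=1$. Then $e=ab\subseteq A_1$ and $V-\core(\B_1)=\{c\}\subseteq A_2$. Put $Z:=V-A_1-A_2$. Switch $H_1$ at $c$ if necessary, so that all of $A_2$ has the same neighbors in $V-e$. The only possible edges meeting $A_1$ are now $ac$ and $bc$, and these are the only possible free pairs of $\G$ not inside $Z$. Each $z\in Z$ is adjacent to all of $A_2$, as otherwise the singletons of $A_1\cup(A_2-c)\cup\{z\}$ would contradict \eqref{eq:max}. Switching at $A_1$ shows that $\G+e$ has a structure of type II with classes $A_1,A_2,Z$.
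\end{proof}

\section{Proofs of the central results}\label{sec:proofs}

Fix a drawing $f$ of the complete graph on $V$ for which both alternatives of Theorem \ref{thm:winding} fail. We apply the words defined for patterns to cells, segments, and nodes.

\subsection{All patterns of the drawing are good}

\begin{lemma}\label{lem:all-good}
Every cell, segment, and node is good. Every node $f(v)$ has a large barrier which lies in $V-v$.
\end{lemma}

\begin{proof}
Call a segment of an edge $e$ \emph{light} if $e$ is light for its pattern. Let us follow $e$ from a light segment to the next node.

Suppose that this node is a crossing with an edge $e'$. We claim that $e$ is light for the pattern of the node, and hence that the next segment of $e$ is light. If $e'$ meets $e$, the same $e$-barrier works. Otherwise put $U:=V-e-e'$, which has $3(r-2)\geq12$ elements. By \ref{B:delete}, a barrier of weight at least $2r-4$ lies in $U$. Since alternative (2) fails, Corollary \ref{crl:packing} gives a barrier in $U$ of weight at least $2r-3$. It has at least $r$ blocks by \ref{B:count}. By Lemma \ref{lem:finest} it has a common witness with a finest $e$-barrier of the segment. This witness has at most $r-2$ disjoint edges in $V-e$, and at most $r-3$ in $U$. After adding $e'$ it still has at most $r-2$ disjoint edges in $V-e$, and the claim follows from \ref{B:matching}.

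Suppose that the node is an endpoint $f(v)$. The $e$-barrier lies in $V-v$. Since alternative (1) fails, Corollary \ref{crl:packing} with $m=r-1$ gives a large barrier in $V-v$. By \ref{B:delete}, all segments at $f(v)$ are then light.

The unbounded cell has the empty graph as a representative, so the segments on its boundary are light. Starting from one of them, we reach both endpoints of its edge, then all vertices, and then all segments. So all segments are light, and the statement on $f(v)$ holds.

The unbounded cell is good. If a cell is good, then by Proposition \ref{prop:extend} so is each segment on its boundary, and hence so is the cell on the other side. Thus all cells and segments are good. At a crossing of $e$ and $e'$, the pair $e$ is light for the pattern of the node, and therefore for that of an incident segment of $e'$. Proposition \ref{prop:extend}, applied to this segment, shows that the node is good.
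\end{proof}

\subsection{The choice of carriers}

By Lemmas \ref{lem:all-good} and \ref{lem:reduce} and Corollary \ref{crl:tight}, every cell, segment, and node has either a large barrier or a tight structure, but not both. In the second case we call it \emph{tight}, and its anchors are well defined. Since barriers and structures survive when free pairs are resolved, the same results give:
\begin{enumerate}[label=\normalfont{(T)}]
\item\label{T} If a cell or segment is tight, then so is every segment or node on its boundary. Its anchors are anchors there as well, and the links between them have the same parities.
\end{enumerate}

For each node or segment which is not tight we choose a large barrier, lying in $V-v$ in the case of $f(v)$. Its carrier is the complete multipartite graph whose parts are the blocks. This graph is connected and has no edge in common with a witness, so its closed walks are even. The carrier of a tight node or segment consists of its anchors and one link for every two of them. It is a point, a path, or an even hexagon.

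At an end of a segment $s$, with node $N$, we choose the transfer vertex as follows.
\begin{itemize}
\item If $s$ is tight, take an anchor of $s$. By \ref{T} it is an anchor of $N$.
\item If $N$ is tight and $s$ is not, take an anchor of $N$. It is spare in the cells next to $s$, so it lies in the core of the barrier of $s$.
\item Otherwise we have two large barriers of the pattern of $s$. By Lemmas \ref{lem:spare}\ref{sp:rows} and \ref{lem:compare}\ref{cmp:cross}, their main part is nonempty. If they are the twin barriers of a split pair $P,P'$, take a vertex outside $P\cup P'$. If not, take a vertex of the main part.
\end{itemize}
The last distinction is the same on both sides of $s$, because the free pair of $s$ avoids the twin set of each twin barrier of $s$.

\subsection{The contribution of a cell}

\begin{proposition}\label{prop:zero}
With these choices, $h(\kappa)=0$ for every cell $\kappa$.
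\end{proposition}

\begin{proof}
We work in the switching class of $\kappa$ and use formula \eqref{eq:holonomy}. For a large barrier $\B$ of $\kappa$, let $\phi_\B$ be the potential of the complete multipartite graph on its blocks. It is the indicator function, restricted to the core, of the set at which $G_\kappa$ must be switched to give a witness. So $\phi_\B+\phi_{\B'}$ is the difference of $\B$ and $\B'$, up to a constant.

\medskip\noindent
\emph{Case 1: $\kappa$ is tight.} By \ref{T}, we may move every transfer vertex to one fixed anchor of $\kappa$ without changing $h(\kappa)$. The closed walk can then be taken constant.

\medskip\noindent
\emph{Case 2: $\kappa$ has a barrier $\B_0$ of weight at least $2r$.} By \ref{B:matching} there is no spare vertex. So there is no split pair, and nothing on the boundary of $\kappa$ is tight. Let $\B_1,\B_2$ be the barriers at two consecutive places of the boundary. Put $S_i:=V-\core(\B_i)$, and let $M_{ij}$ be the main part of $\B_i$ and $\B_j$.

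We have $|S_0|\leq r-2$ and $k(\B_0)\geq r+2+|S_0|$. With \eqref{eq:blocks} it follows that Lemma \ref{lem:compare}\ref{cmp:cross} applies to $\B_0,\B_i$ for $i=1,2$, and that their numbers of blocks meeting the common core add up to at least $2r+2$. It applies to $\B_1,\B_2$ by Lemma \ref{lem:spare}\ref{sp:rows}. Thus $M_{ij}=V-S_i-S_j$ unless $\B_i,\B_j$ form a cross. For a cross, $|M_{ij}|\geq2r-2$, and even $|M_{ij}|\geq 2r$ if $0\in\{i,j\}$.

We claim that $M_{01}\cap M_{02}\cap M_{12}\neq\emptyset$. If there is no cross, this holds as $|S_0|+|S_1|+|S_2|<|V|$. If there is one, its main part is too large to lie in the third set $S_l$. If there are two, their main parts intersect, and the intersection avoids all three sets $S_l$. If there are three, the sizes of the main parts add up to at least $6r-2>2|V|$.

Normalize $\phi_{\B_i}$ to agree with $\phi_{\B_0}$ on $M_{0i}$. By the claim, $\phi_{\B_1}+\phi_{\B_2}$ vanishes on $M_{12}$, which contains the transfer vertex. So every term of \eqref{eq:holonomy} is zero.

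\medskip\noindent
\emph{Case 3: $\kappa$ has a large barrier, but none of weight at least $2r$.} By Corollary \ref{crl:packing} there is a spare vertex. As noted in Section \ref{sec:spare}, we can choose a spare vertex $x$ outside the sets of all split pairs. Normalize $\phi_\B(x)=0$ for every large barrier $\B$ with odd blocks. By Lemma \ref{lem:spare}\ref{sp:const} and the choice of the transfer vertices, every term of \eqref{eq:holonomy} between two barriers is zero. It remains to treat the tight part of the boundary.

\begin{claim*}
Let $\sigma_i$ be tight, and let $\B$ be any large barrier of $\kappa$ with odd blocks. Then $\phi_i+\phi_\B$ takes the same value at $y_{i-1}$ and $y_i$. If $\sigma_i$ is of type III, then $\kappa$ has no split pair.
\end{claim*}

In type I the two vertices are equal. In type II, since $\B$ has at least $r$ blocks, its core has a vertex $p\notin T$ outside the blocks of $a$ and $b$. The path $a\,p\,b$ is a link, and it runs between different blocks of $\B$, which gives the assertion.

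In type III the cell inherits the structure. If two or three pairs of $T$ were active for $\kappa$, it would be tight, of type I or III. As $\sigma_i$ has at most two free pairs, exactly one pair is active for $\kappa$, say $bc$, and $\sigma_i$ is a crossing of $ab$ and $ac$. The two neighboring segments are tight of type I, with anchors $b$ and $c$. So $\{y_{i-1},y_i\}=\{b,c\}$. The maximal twin sets of $\kappa$ are $X$, $Y-b$, $Z-c$, and three singletons, so there is no split pair. The link of $b$ and $c$ passes through $X$, so the assertion holds for the twin barrier of $X$. As $b$ and $c$ are spare, it holds for $\B$ by Lemma \ref{lem:spare}\ref{sp:const}. This proves the claim.

\smallskip
If the whole boundary is tight, the claim lets us replace every $\phi_i$ in \eqref{eq:holonomy} by one $\phi_\B$, and $h(\kappa)=0$. Otherwise consider a maximal run $\sigma_1,\ldots,\sigma_j$ of tight places. By \ref{T} it begins and ends with a node. Let $\B$ and $\B'$ be the barriers of the segments before and after it. By the claim we can normalize $\phi_1,\ldots,\phi_j$ so that the terms at $y_0,\ldots,y_j$ add up to $(\phi_\B+\phi_{\B'})(y_j)$. The claim also shows that $\phi_\B+\phi_{\B'}$ has the same value at all of $y_0,\ldots,y_j$. These vertices are anchors, and hence spare.

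Suppose that this value is $1$. By Lemma \ref{lem:spare}\ref{sp:const}, $\B$ and $\B'$ are the twin barriers of a split pair $P,P'$, and $y_0,\ldots,y_j\in P\cup P'$. By the claim, type III does not occur. The anchors $a,b$ of a structure of type II cannot lie one in $P$ and one in $P'$. Indeed, the triples $abt$ with $t\notin T$ all have the same parity, whereas a pair $pp'$ lies in $r$ odd and $2r-4$ even triples. So all $y_i$ lie in the same one of $P,P'$. Reversing the run if necessary, we may assume that $y_0\in P$.

Let $e$ be the free pair of the segment which carries $\B$. It avoids $P$, and it is loose in the structure of $\sigma_1$. We find $p\in P$ and $u\notin P$ which lie in at most three common odd triples, contradicting \eqref{eq:split}.

If $\sigma_1$ is of type I, then $a=y_0\in P$, so $e\subseteq Z$. Vertices of different classes lie in a common odd triple. So the $r-2$ vertices of $P-a$ lie in one class, which is not $Z$ because $e$ avoids $P$. Let $u$ be the remaining vertex of this class, and let $p\in P-a$. Then $put$ is even for all $t\neq a$.

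If $\sigma_1$ is of type II, take $p\in P-T$. It lies in no odd triple with $y_0\in X$, so $p\in X$. As $|X|=r$, there is a vertex $u\in X-P$. Then $put$ is even for all $t\notin T$.

Thus every run contributes $0$, and $h(\kappa)=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:winding}]
For a drawing in which both alternatives fail, Proposition \ref{prop:zero} contradicts Lemma \ref{lem:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The numbers $2,3,4,5$ are prime powers, so by Theorem \ref{thm:prime-power} we may assume that $r\geq6$. Suppose that $f$ is a counterexample. By compactness, so is every map sufficiently close to $f$. Approximate $f$ on the $1$-skeleton by a drawing, and extend the small difference over the simplex. We may thus assume that $f$ restricts to a drawing of $K_{3r-2}$. A point around which the boundary of a triangle has odd winding number lies in the image of this triangle. So either alternative of Theorem \ref{thm:winding} gives $r$ pairwise disjoint faces whose images have a common point, a contradiction.
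\end{proof}

\begin{proof}[Proof of Corollary \ref{crl:birch}]
Set aside two vertices $x,y$, and apply Theorem \ref{thm:winding} to the others. The triangles obtained have odd winding number around all points near the vertex or crossing in question. In case (1), with vertex $v$, the triangle $vxy$ has odd winding number on one side of the edge $vx$ near $f(v)$. In case (2), with edges $e$ and $e'$, the triangles $e+x$ and $e'+y$ both have odd winding number in one of the four corners at the crossing.
\end{proof}

\end{document}
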